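# General modules and elementary components of linear dimension on Quot schemes of points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hilbert scheme of $n$ points on $\mathbb A^3$ has, for infinitely many $n$, an elementary component of dimension at most $(12+o(1))n$. For commuting triples of $n\times n$ matrices, and hence for Quot schemes of large rank, we find infinitely many elementary components whose dimension exceeds that of the principal component by only $O(n^{2/3})$. We also prove that, with one classical exception, the cokernel of a general overdetermined matrix of forms in at least three variables is not smoothable once its size or degree is large. The results rest on one observation: the tangent space to a reduced component of a Quot scheme at a general point is a module over the polynomial ring.

## 1. Introduction

### 1.1. Overview

The Quot scheme $\mathrm Q_{r,n}=\operatorname{Quot}_{\mathbb A^N}(\mathscr O^{\oplus r},n)$ parametrises the length $n$ quotients of $S^r$, where $S=\mathbb C[x_1,\dots,x_N]$. For $N=3$ it is the critical locus of the potential $\operatorname{Tr}A[B,C]$. Ricolfi and Savvas [RS] proved that this critical locus is the local model, as a d-critical scheme, for the Quot schemes of points of vector bundles on any projective Calabi–Yau 3-fold. Degree zero Donaldson–Thomas theory is therefore built on this one space, yet very little is known about its irreducible components.

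The *principal component* of $\mathrm Q_{r,n}$ is the closure of the locus of quotients supported at $n$ distinct points. It has dimension $(r+N-1)n$, and its points are called *smoothable*. A component is *elementary* if its general member is supported at one point. Every component is generically a product of elementary ones.

### 1.2. Motivation

In dimension three, non-principal components are detected by exhibiting families too large to be smoothable. This method is due to Iarrobino [I1, I2] for Hilbert schemes and to Guralnick [G] for commuting triples; see [Š] for recent work. It yields elementary components of dimension growing like $n^{4/3}$ in the first case, and with about $n^2$ moduli in the second. It leaves two questions open.

1. Is the module defined by a fixed number of general equations smoothable? The family of five general ternary forms of degree $d$ has dimension of order $d^2$, while the length has order $d^3$. Comparing dimensions says nothing here.
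2. How small can elementary components be? For $N\geq4$ small components are known [IE, SS], and are certified by tangent space computations [J1]. For $N=3$ it is an open problem whether any component is smaller than the principal one [J2, Problem IV].

We answer the first question asymptotically. For the second, we construct elementary components of linear dimension, which for Quot schemes come asymptotically as close as possible to the threshold. We do **not** decide whether a component below the threshold exists, and we do not describe the general members of our components explicitly.

### 1.3. Main results

#### 1.3.1. General modules

The cokernel of a general $r\times(r+\rho)$ matrix of forms of degree $d\ge1$ has finite length when $\rho\geq N-1$. It is classically smoothable if $N\le 2$ or $\rho=N-1$. It is also smoothable for four ternary forms, which are linked to a Pfaffian ideal [BE]. These are essentially the only cases.

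**Theorem A.** *Fix $N\geq3$ and $\rho\geq N$. If $N=\rho=3$, exclude $r=1$. For all but finitely many pairs $(r,d)$, the cokernel of a general $r\times(r+\rho)$ matrix of forms of degree $d$ in $N$ variables is not smoothable.*

For instance, five general ternary forms of degree $10$ define a non-smoothable subscheme of $\mathbb A^3$.

#### 1.3.2. Elementary components of Quot schemes

Let $\mathcal M_n$ be the stack of $S$-modules of length $n$. Its principal component has dimension $(N-1)n$.

**Theorem B.**

1. *Fix $N\geq3$ and $\rho\geq N$. There are elementary components $Z_i\subset\mathcal M_{n_i}$, with $n_i\to\infty$, such that $\dim Z_i<\rho n_i$ and $\dim Z_i/n_i\to\rho$.*
2. *Let $N=3$. There is a constant $C$ such that, for infinitely many $n$, the stack $\mathcal M_n$ has an elementary component $Z$ with*
$$2n<\dim Z\leq 2n+Cn^{2/3}.$$

The same statements hold for the variety of commuting matrices after adding $n^2$ to all dimensions. They hold for $\mathrm Q_{r,n}$, with $r\ge n$, after adding $rn$.

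#### 1.3.3. The Hilbert scheme

**Theorem C.** *There are elementary components $H_i\subset\operatorname{Hilb}^{n_i}\mathbb A^3$, with $n_i\to\infty$, such that*
$$3n_i<\dim H_i\leq(12+o(1))\,n_i.$$

Elementary components depend only on the étale local geometry of the ambient variety. Theorems B and C therefore carry over to any smooth variety of the same dimension.

**Conventions.** We work over $\mathbb C$ and write $\mathfrak m=(x_1,\dots,x_N)$. Components carry their reduced structure. Generators and relations of a module supported at a point are counted minimally, over the local ring at that point.

## 2. Background material

### 2.1. Quot schemes and the stack of modules

The tangent space to $\mathrm Q_{r,n}$ at $M=S^r/R$ is the $S$-module $\operatorname{Hom}_S(R,M)$. Evaluation on $m$ generators of $R$ identifies it with a submodule of $M^m$.

The forgetful map $\mathrm Q_{r,n}\to\mathcal M_n$ is smooth of relative dimension $rn$, and its fibres are open in affine spaces [RS, §2.4]. Thus the components of $\mathrm Q_{r,n}$ correspond to those components of $\mathcal M_n$ whose general member is a quotient of $S^r$.

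The direct sum map is étale on tuples of modules with disjoint supports; compare [RS, Lemma 4.2] and [JŠ, §4.4]. It follows that a general member of a component $Z\subset\mathcal M_n$ is a direct sum of general members of elementary components $Z_j\subset\mathcal M_{\ell_j}$, with
$$n=\sum_j\ell_j,\qquad \dim Z=\sum_j\dim Z_j. \tag{2.1}$$

For an elementary component $Z\subset\mathcal M_\ell$, let the general member have $a(Z)$ generators and $a(Z)+\delta(Z)$ relations. When $N=3$, define the *excess* of $Z$ by $e(Z)=\dim Z-2\ell$.

### 2.2. Two facts from commutative algebra

Let $N=3$, and let $\psi$ be an $a\times(a+2)$ matrix. Wherever $\operatorname{coker}\psi$ has finite length, it is resolved by the self-dual Buchsbaum–Rim complex [E, §A2.6]
$$0\to S^a\xrightarrow{\psi^t}S^{a+2}\to S^{a+2}\xrightarrow{\psi}S^a. \tag{2.2}$$
For a general matrix of linear forms, the cokernel has length $\binom{a+2}{3}$.

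Lech's inequality [L] states that an ideal $I$ of colength $n$ in a regular local ring of dimension $3$ has multiplicity at most $6n$. Taking a minimal reduction, we see that such an ideal of $S_{\mathfrak m}$ contains a regular sequence $g_1,g_2,g_3$ of colength at most $6n$.

## 3. Proof of Theorem A

In this section we assume the following result, which is proved in Section 4.

**Theorem 3.1.** *Let $Z$ be a component of $\mathrm Q_{r,n}$, and let $h\colon U\to Z$ be a morphism from a smooth variety. For general $u\in U$, the $S$-submodule of $T_{h(u)}\mathrm Q_{r,n}$ generated by the image of $\mathrm dh_u$ has dimension at most $\dim Z$.*

Put $m=r+\rho$, with $\rho\geq N$. Let $U$ be the open set of $r\times m$ matrices of forms of degree $d$ whose cokernel has the generic Hilbert function. These cokernels form a flat family, of some length $n$. Set
$$c=\dim S/\mathfrak m^d=\binom{d+N-1}{N}.$$

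**Proposition 3.2.** *Every component $Z\subset\mathrm Q_{r,n}$ containing this family satisfies*
$$\dim Z\geq m(n-rc)+N.$$
*In particular, the general cokernel is not smoothable if*
$$(\rho-N+1)\,n>mrc-N. \tag{3.1}$$

*Proof.* Components are invariant under translations. Hence we have a morphism
$$h\colon U\times\mathbb A^N\to Z,\qquad (A,p)\mapsto\operatorname{coker}A(x-p).$$
Consider its differential at a general point, which we may translate to $(A,0)$. Put $M=\operatorname{coker}A$, and use the columns of $A$ to embed the tangent space of $\mathrm Q_{r,n}$ in $M^m$.

Varying $A$ gives all of $(M_d)^m$. Since $M$ is generated in degree $0$, this subspace generates $(M_{\geq d})^m$, which has dimension $m(n-rc)$.

Varying $p$ gives the span of the matrices $\partial A/\partial x_i\in(M_{d-1})^m$. These are linearly independent. Otherwise, after a linear change of coordinates, $A$ would not involve one of the variables, and $M$ would have infinite length.

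Theorem 3.1 now gives the inequality. If the general cokernel is smoothable, we may take $Z$ to be the principal component, of dimension $(r+N-1)n$. This contradicts (3.1). ∎

We need only the elementary lower bound for $n$ familiar from Fröberg's work [F]. Counting generators and relations in degrees at most $s$, for any $s\geq d$, gives
$$n\geq P(s):=r\binom{s+N}{N}-m\binom{s-d+N}{N}. \tag{3.2}$$

*Proof of Theorem A.* We first treat large $r$, uniformly in $d$. The ratio of the two binomial coefficients in (3.2) is
$$\prod_{i=1}^N\frac{s-d+i}{s+i}\leq1-\frac d{s+N}.$$
Hence
$$P(s)\geq\binom{s+N}{N}\left(\frac{md}{s+N}-\rho\right).$$
Assume $m\geq4\rho(N+1)$ and take $s=\lfloor md/2\rho\rfloor-N$. Then $s\geq md/4\rho\geq d$, and
$$n\geq\frac{\rho}{N!}\left(\frac{md}{4\rho}\right)^N. \tag{3.3}$$
On the other hand, $mrc\leq m^2d^N$. Since $N\geq3$, inequality (3.1) holds for all $d$ once $r$ exceeds a bound depending only on $N$ and $\rho$.

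It remains to fix $r$ and let $d\to\infty$. Put
$$\nu=N-1,\qquad \alpha=m^{1/\nu},\qquad\beta=r^{1/\nu},\qquad\gamma=\alpha-\beta.$$
For $s=\lfloor\alpha d/\gamma\rfloor$ we have
$$P(s)\sim\frac{d^N}{N!}\cdot\frac{r\alpha^N-m\beta^N}{\gamma^N}=\frac{d^N}{N!}\cdot\frac{mr}{\gamma^{\nu}},\qquad mrc\sim\frac{d^N}{N!}\cdot mr.$$
So (3.1) holds for large $d$ provided that
$$\rho-\gamma^\nu>\nu. \tag{3.4}$$

For fixed $\rho$, the left side of (3.4) is strictly increasing in $r$, by concavity of $t\mapsto t^{1/\nu}$. For $r=1$ it equals $\sum_{i=1}^{\nu-1}\binom\nu i\gamma^i$, which is strictly increasing in $\rho$. Its minimum is therefore attained only at $r=1$, $\rho=\nu+1$.

At that point (3.4) reads $\gamma<1$, that is, $\nu+2<2^\nu$. This is true for $\nu\geq3$ and becomes an equality for $\nu=2$. Thus (3.4) holds unless $(N,\rho,r)=(3,3,1)$. ∎

**Remark 3.3.** The criterion is effective. In each row below, (3.1) holds and the general cokernel is not smoothable.

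| $N$ | $r\times m$ | $d$ | lower bound for $n$ | $mrc-N$ |
|---|---|---|---|---|
| $3$ | $1\times5$ | $10$ | $P(16)=549$ | $1097$ |
| $3$ | $12\times15$ | $1$ | $P(7)=180$ | $177$ |
| $4$ | $1\times5$ | $5$ | $P(10)=371$ | $346$ |

## 4. The tangent spaces to a component

We now prove Theorem 3.1. First we show that multiplication by $S$ preserves the tangent vectors to arcs. Then we pass from general points of $Z$ to subvarieties by semicontinuity.

### 4.1. General points

**Proposition 4.1.** *Let $z$ be a smooth point of a component $Z\subset\mathrm Q_{r,n}$, lying on no other component. Then $T_zZ$ is an $S$-submodule of $T_z\mathrm Q_{r,n}$.*

The Quot scheme itself may be non-reduced at $z$.

*Proof.* Write $z=[M=S^r/R]$, and take $v\in T_zZ$ and $g\in S$. Choose an arc $\operatorname{Spec}\mathbb C[[t]]\to Z$ with tangent vector $v$. For $k\geq1$, put $S^{(k)}=S[t]/(t^k)$. The arc gives compatible quotients $M^{(k)}$ of $(S^{(k)})^r$, flat over $\mathbb C[t]/(t^k)$.

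Let $\sigma$ be the $S$-algebra endomorphism of $S^{(k)}$ defined by $\sigma(t)=gt$. We claim that $\sigma^*M^{(k)}$ is again a flat deformation of $M$.

Choose a free resolution $F_\bullet$ of $M^{(k)}$ over $S^{(k)}$. By flatness, its reduction modulo $t$ resolves $M$. Since $\sigma$ is the identity modulo $t$, the complex $\sigma^*F_\bullet$ has the same reduction. A complex of free modules lifting a resolution has flat zeroth homology, by the relation-lifting criterion for flatness. This proves the claim.

The quotients $\sigma^*M^{(k)}$ are compatible, so they define an arc $\operatorname{Spec}\mathbb C[[t]]\to\mathrm Q_{r,n}$ through $z$. Its source is integral and $Z$ is the only component through $z$, so it factors through $Z$.

Modulo $t^2$, the original arc has relations $f+t\,\widetilde v(f)$, where $f\in R$ and $\widetilde v(f)\in S^r$ lifts $v(f)$. The new arc has relations $f+tg\,\widetilde v(f)$. Its tangent vector is $gv$, so $gv\in T_zZ$. ∎

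### 4.2. Subvarieties

*Proof of Theorem 3.1.* Let $\pi\colon Y\to Z$ be a resolution of singularities. For $y\in Y$, set
$$\mu(y)=\dim_{\mathbb C}\,S\cdot\operatorname{im}(\mathrm d\pi_y).$$
By Proposition 4.1, $\mu(y)=\dim Z$ for general $y$.

We claim that $\mu$ is lower semicontinuous. Let $\mathcal V$ be the rank $n$ tautological bundle on $Y$, with its action of $S$. Over an affine open subset of $Y$, choose generators $f_1,\dots,f_q$ of the kernel of the universal quotient. By flatness they generate the kernel in every fibre. Differentiating along $Y$ gives a map of vector bundles
$$T_Y\to\mathcal V^{\oplus q},\qquad\xi\mapsto(\xi f_1,\dots,\xi f_q).$$
Under the embedding of §2.1, its fibre at $y$ is $\mathrm d\pi_y$. By the Cayley–Hamilton theorem, $\mu(y)$ is the rank at $y$ of the induced bundle map
$$S_{\leq Nn}\otimes T_Y\to\mathcal V^{\oplus q}.$$
This proves the claim. Consequently $\mu(y)\leq\dim Z$ for every $y\in Y$.

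Let $W$ be the closure of $h(U)$, and let $W'\subset Y$ be a subvariety dominating $W$. By generic smoothness, over a general $w\in W$ there is a point $y\in W'$ with $T_wW\subset\operatorname{im}(\mathrm d\pi_y)$. For general $u$ we may take $w=h(u)$. Then $\operatorname{im}(\mathrm dh_u)\subset\operatorname{im}(\mathrm d\pi_y)$, and the theorem follows. ∎

## 5. Elementary components of $\mathcal M_n$

For matrices of linear forms, the lower bound of Proposition 3.2 almost meets a simple upper bound. We show that this forces long elementary summands to appear. We then use linkage to increase their length while keeping their excess.

### 5.1. Two dimension bounds

**Lemma 5.1.** *Let $Z\subset\mathcal M_\ell$ be elementary, with $a=a(Z)$ and $\delta=\delta(Z)$. Then*
$$\dim Z\leq\delta\ell-a(a+\delta)+N.$$

*Proof.* The corresponding component of $\mathrm Q_{a,\ell}$ has dimension $\dim Z+a\ell$. A dense open subset of it consists of the translates of a variety $W$ of quotients $M=S^a/R$, supported at the origin and with $R\subset\mathfrak mS^a$.

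The condition $R\subset\mathfrak mS^a$ holds scheme-theoretically on $W$, because $W$ is reduced. Therefore tangent vectors to $W$ lie in $\operatorname{Hom}_S(R,\mathfrak mM)$. At a general point this space has dimension at most $(a+\delta)(\ell-a)$. Thus $\dim Z+a\ell\leq(a+\delta)(\ell-a)+N$. ∎

**Lemma 5.2.** *Let $n$ be the length of the cokernel of a general $r\times m$ matrix of linear forms, where $\rho=m-r\geq N$. There are elementary components $Z_j\subset\mathcal M_{\ell_j}$ such that*
$$\delta(Z_j)\leq\rho,\qquad\sum_j\ell_j=n,\qquad\sum_j\dim Z_j\geq\rho n-mr.$$

*Proof.* Let $Z\subset\mathrm Q_{r,n}$ be a component containing the general cokernels. Proposition 3.2 gives $\dim Z\geq m(n-r)$. The corresponding component of $\mathcal M_n$ therefore has dimension at least $\rho n-mr$. Decompose it as in (2.1).

It remains to bound $\delta(Z_j)$. Consider the closed subset of $\mathrm Q_{r,n}\times\mathbb A^N$ where the universal kernel needs more than $m$ local generators. It lies in the support of the universal quotient, which is finite over $\mathrm Q_{r,n}$. So its image in $\mathrm Q_{r,n}$ is closed, and this image contains none of our cokernels. Hence every local summand of a general member of $Z$ has a presentation with $r$ generators and $m$ relations. Passing to a minimal presentation gives $\delta(Z_j)\leq\rho$. ∎

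*Proof of Theorem B(1).* Fix $\rho$ and apply Lemma 5.2. Put $\varepsilon_j=\rho\ell_j-\dim Z_j$ and $\delta_j=\delta(Z_j)$. Lemma 5.1 gives
$$\varepsilon_j\geq(\rho-\delta_j)\ell_j+1+\delta_j-N\geq\rho+1-N\geq1. \tag{5.1}$$
Also $\sum_j\varepsilon_j\leq mr$. Thus some $j$ satisfies
$$\frac1{\ell_j}\leq\frac{\varepsilon_j}{\ell_j}\leq\frac{mr}{n}.$$
By (3.3), the right side tends to $0$ as $r\to\infty$. For these components, $\ell_j\to\infty$ and $\dim Z_j/\ell_j\to\rho$ from below. ∎

**Remark 5.3.** By (5.1), the components just constructed have $\delta=\rho$ for large $r$.

### 5.2. Linkage

From now on $N=3$. That linkage preserves deformation theory is a classical principle; see [PS], and [JRS] for its use on $\operatorname{Hilb}^n\mathbb A^3$. We need a version for modules that also keeps track of supports.

**Proposition 5.4.** *Let $Z\subset\mathcal M_\ell$ be elementary, with $a=a(Z)$ and $\delta=\delta(Z)\geq3$. There is an elementary component $Z'\subset\mathcal M_{\ell'}$ such that*
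$$e(Z')=e(Z),\qquad a(Z')=\delta-2,\qquad\ell+\ell'\geq\binom{a+2}{3}.$$
*Moreover, there are a module $M=S^a/R$ in $Z$, supported at the origin, and a map $\psi_0\colon S^{a+2}\to R$, such that $L=(R/\operatorname{im}\psi_0)_{\mathfrak m}$ has length $\ell'$ and $\delta-2$ generators.*

*Proof.* **Choice of the link.** Let $Z^\circ\subset Z$ be the dense open set of smooth points that lie on no other component and have the generic numbers of generators and relations.

Consider the pairs $(M,\psi_0)$ such that:

- $M=S^a/R$ belongs to $Z^\circ$ and is supported at the origin;
- $\psi_0$ is an $a\times(a+2)$ matrix with columns in $R$;
- $B=(\operatorname{coker}\psi_0)_{\mathfrak m}$ has finite length.

Such pairs exist, since $R\supset\mathfrak m^\ell S^a$. Choose one for which the length $\lambda$ of $B$ is minimal. Adding general linear combinations of generators of $R$ to the columns does not increase $\lambda$, by semicontinuity. So we may assume that the columns are independent in $R/\mathfrak mR$. Then $L=\ker(B\to M)$ has length $\ell'=\lambda-\ell$ and exactly $\delta-2$ generators.

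The entries of $\psi_0$ lie in $\mathfrak m$. Counting modulo $\mathfrak m^a$ gives
$$\lambda\geq a\binom{a+2}{3}-(a+2)\binom{a+1}{3}=\binom{a+2}{3}.$$

**A smooth correspondence.** Let $V$ be the space of $a\times(a+2)$ matrices with entries of degree at most $D$. Take $D\geq\lambda$, large enough that $\psi_0\in V$.

The support of the universal cokernel on $V\times\mathbb A^3$ is quasi-finite over $V$ at $(\psi_0,0)$. Over a connected étale neighbourhood $V'$ of $\psi_0$, it therefore has an open and closed part that is finite over $V'$ and whose fibre at $\psi_0$ is supported at the origin. Let $\mathcal B$ be the corresponding summand of the cokernel.

Near its support, $\mathcal B$ is resolved by (2.2), compatibly with base change. Hence $\mathcal B$ is locally free of rank $\lambda$ over $V'$. By Grothendieck duality and the self-duality of (2.2),
$$\mathcal Hom_{\mathscr O_{V'}}(\mathcal B,\mathscr O_{V'})\cong\mathcal Ext^3(\mathcal B,\mathscr O_{V'\times\mathbb A^3})\cong\mathcal B. \tag{5.2}$$

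Let $\mathcal P\to V'$ be the relative Quot scheme of length $\ell$ quotients of $\mathcal B$. It is étale over the incidence scheme
$$\{(\psi,S^a/R')\in V\times\mathrm Q_{a,\ell}\ :\ \operatorname{im}\psi\subset R'\}.$$
Vectors of degree at most $D$ surject onto every quotient of $S^a$ of length at most $\lambda$. So the incidence scheme is a vector bundle of rank $\dim V-(a+2)\ell$ over $\mathrm Q_{a,\ell}$. It follows that the map $\mathcal P\to\mathcal M_\ell$ recording the quotient is smooth, of relative dimension $\dim V-2\ell$.

By (5.2), taking the dual of the kernel identifies $\mathcal P$ with the relative Quot scheme of length $\ell'$ quotients of $\mathcal B$. Duality is an automorphism of $\mathcal M_{\ell'}$. So the map $\mathcal P\to\mathcal M_{\ell'}$ recording the kernel is smooth, of relative dimension $\dim V-2\ell'$.

Since $M\in Z^\circ$, the scheme $\mathcal P_{\mathrm{red}}$ is smooth at the point $[B\to M]$. Therefore $L$ lies on a unique component $Z'\subset\mathcal M_{\ell'}$, and
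$$\dim Z'-2\ell'=\dim Z-2\ell.$$

**The support.** At any nearby point of $\mathcal P$, the quotient still belongs to $Z^\circ$, so it is supported at a single point $p$. By translation and the minimality of $\lambda$, the fibre of $\mathcal B$ has length at least $\lambda$ at $p$. The whole fibre is therefore supported at $p$, and so is the kernel. Smooth maps are open, so $Z'$ is elementary.

Each nearby kernel is the quotient of a module with $a+\delta$ generators by $a+2$ elements, so it needs at least $\delta-2$ generators. By semicontinuity at $L$, it needs exactly $\delta-2$. ∎

*Proof of Theorem B(2).* By Lemma 5.1, an elementary component with $\delta\leq2$ has dimension at most $\delta\ell+2-\delta\le2\ell$. So every elementary component of positive excess has $\delta\geq3$, and Proposition 5.4 applies to it.

Take $k\geq14$, and apply Lemma 5.2 with $r=6k$ and $m=8k$. By (3.2), $n\geq P(5)=56k$. A block diagonal sum of $k$ general $6\times8$ linear matrices has cokernel of length $56k$. Thus $n=56k$ by semicontinuity, and
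$$\sum_j\dim Z_j\geq112k^2-48k^2=64k^2.$$

One of these components, say $Z\subset\mathcal M_\ell$, therefore has $\dim Z\geq\frac87k\ell$. It also has $\ell\leq56k$ and $\delta(Z)\leq2k$. Lemma 5.1 now gives
$$\delta(Z)\geq\tfrac87k-2\geq k,\qquad0<e(Z)\leq112k^2.$$

Apply Proposition 5.4 twice, obtaining $Z'\subset\mathcal M_{\ell'}$ and $Z''\subset\mathcal M_{\ell''}$. Both have excess $e(Z)$. Since $a(Z')\geq k-2$, we have $\ell'+\ell''\geq\binom k3$. So one of the two has length at least $\frac12\binom k3$ and positive excess at most $112k^2$. Letting $k\to\infty$ completes the proof. ∎

## 6. The special case of the Hilbert scheme

A component with $\delta=3$ is linked to a component of cyclic modules. To obtain Theorem C, we must show that the linked modules are not too short.

**Lemma 6.1.** *Let $Z\subset\mathcal M_\ell$ be elementary, with $\delta(Z)=3$ and $\dim Z=3\ell-\varepsilon$. The linked component of Proposition 5.4 has length $\ell'\geq(2\ell-3\varepsilon)/18$.*

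*Proof.* Take $M=S^a/R$, $\psi_0$ and $L$ as in Proposition 5.4, and localise $S$ at $\mathfrak m$. The module $L$ is cyclic, so $L\cong S/I$ for an ideal $I$ of colength $\ell'$. The exact sequence $S^{a+2}\to R\to S/I\to0$ gives
$$0\to(0:_MI)\to\operatorname{Hom}_S(R,M)\to M^{a+2}.$$
The middle term is the tangent space to $\mathrm Q_{a,\ell}$ at $M$. Its dimension is at least $a\ell+\dim Z=(a+3)\ell-\varepsilon$. Therefore $(0:_MI)$ has codimension at most $\varepsilon$ in $M$.

By §2.2, $I$ contains a regular sequence $g_1,g_2,g_3$ such that $A=S/(g_1,g_2,g_3)$ has length at most $6\ell'$. We estimate
$$\tau=\dim\operatorname{Tor}_1^S(M,A)-\dim\operatorname{Tor}_0^S(M,A)$$
in two ways.

The Koszul complex of $(g_1,g_2,g_3)$ on $M$ gives $\tau=2\ell-\operatorname{rank}\partial_2$, where $\partial_2\colon M^3\to M^3$ is the middle differential. This map kills $(0:_MI)^3$, so $\tau\geq2\ell-3\varepsilon$.

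On the other hand, $M$ has $a$ generators and $a+3$ relations. Tensoring its minimal resolution with $A$ gives $\tau\leq3\dim A\leq18\ell'$. ∎

*Proof of Theorem C.* Apply Theorem B(1) and Remark 5.3 with $\rho=3$. We obtain elementary components $Z_i\subset\mathcal M_{\ell_i}$ with
$$\delta(Z_i)=3,\qquad\dim Z_i=3\ell_i-\varepsilon_i,\qquad\ell_i\to\infty,\qquad\varepsilon_i/\ell_i\to0.$$

Let $Z_i'\subset\mathcal M_{n_i}$ be the linked components. Since $a(Z_i')=1$, they correspond to elementary components $H_i\subset\operatorname{Hilb}^{n_i}\mathbb A^3$, of dimension
$$\dim H_i=3n_i+e(Z_i')=3n_i+\ell_i-\varepsilon_i.$$
This exceeds $3n_i$ for large $i$. Lemma 6.1 gives $n_i\geq(\frac19-o(1))\,\ell_i$. Hence $n_i\to\infty$ and $\dim H_i\leq(12+o(1))\,n_i$. ∎

## References

[BE] D. Buchsbaum, D. Eisenbud, *Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3*, Amer. J. Math. 99 (1977).

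[E] D. Eisenbud, *Commutative algebra with a view toward algebraic geometry*, Springer, 1995.

[F] R. Fröberg, *An inequality for Hilbert series of graded algebras*, Math. Scand. 56 (1985).

[G] R. Guralnick, *A note on commuting pairs of matrices*, Linear Multilinear Algebra 31 (1992).

[I1] A. Iarrobino, *Reducibility of the families of 0-dimensional schemes on a variety*, Invent. Math. 15 (1972).

[I2] A. Iarrobino, *Compressed algebras: Artin algebras having given socle degrees and maximal length*, Trans. Amer. Math. Soc. 285 (1984).

[IE] A. Iarrobino, J. Emsalem, *Some zero-dimensional generic singularities; finite algebras having small tangent space*, Compositio Math. 36 (1978).

[J1] J. Jelisiejew, *Elementary components of Hilbert schemes*, arXiv:1710.06124.

[J2] J. Jelisiejew, *Open problems in deformations of Artinian algebras, Hilbert schemes and around*, arXiv:2307.08777.

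[JRS] J. Jelisiejew, R. Ramkumar, A. Sammartano, *The Hilbert scheme of points on a threefold, I*, arXiv:2409.17009.

[JŠ] J. Jelisiejew, K. Šivic, *Components and singularities of Quot schemes and varieties of commuting matrices*, arXiv:2106.13137.

[L] C. Lech, *Note on multiplicities of ideals*, Ark. Mat. 4 (1960).

[PS] C. Peskine, L. Szpiro, *Liaison des variétés algébriques I*, Invent. Math. 26 (1974).

[RS] A. T. Ricolfi, M. Savvas, *The d-critical structure on the Quot scheme of points of a Calabi–Yau 3-fold*, arXiv preprint, 2021.

[SS] M. Satriano, A. Staal, *Small elementary components of Hilbert schemes of points*, arXiv:2112.01481.

[Š] K. Šivic, *2-step ideals and commuting matrices*, arXiv:2609.24491.
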